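\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\ }

\title{Branching populations under point competition\\ in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a branching population in $\R^2$ and in $\R^3$ whose individuals compete only when they occupy the same point. Formally its density solves $\partial_tX=\Delta X+\theta X-cX^2+\sqrt{2cX}\,\dot W$, the continuum equation of directed percolation. In these dimensions the square has no classical meaning. We prove that the lattice approximations converge once the growth rate is increased by an explicit divergent constant. The limit is a continuous, self-dual Markov process with non-vanishing competition, and it has a phase transition between extinction and survival. As a consequence we determine the critical growth rate of logistic Feller diffusions on $\Z^2$ and $\Z^3$, for weak competition, up to the order of the critical window. The proof rests on a moment identity that contains no divergent term, and on a replacement argument whose stability comes from duality.
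\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Our goal is to construct a spatial branching population in which competition has range zero. Formally, its density obeys
\begin{equation}\label{spde}
\partial_tX=\Delta X+\theta X-cX^2+\sqrt{2cX}\,\dot W,\qquad x\in\R^d,
\end{equation}
where $\dot W$ is space-time white noise. The four terms describe migration, growth, competition, and the fluctuations caused by births and deaths. Any pair of positive competition and branching coefficients is brought to this form by multiplying $X$ by a constant. In physics, \eqref{spde} is known as Reggeon field theory and is the basic continuum model for directed percolation \cite{CS,Jan}.

Our starting point is the work of Blancas, Gufler, Kliem, Tran and Wakolbinger \cite{BGKTW}. They construct a two-type branching population with selection and competition, together with its genealogy, and they outline an extension to compact type spaces with a \emph{bounded} competition kernel. Boundedness allows competitive deaths to be obtained by thinning Poisson processes. Spatial models such as \cite{BP,Eth,FM} also use a kernel of positive range. Equation \eqref{spde} corresponds to a Dirac kernel. For $d\ge2$ this is a singular problem: super-Brownian motion has no density, and a typical individual is surrounded by an infinite density of close relatives.

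We show that for $d=2,3$ the competition among close relatives is compensated exactly by a divergent shift of the growth rate, and that what remains converges to an interacting process (Theorem \ref{main}). In three dimensions the shift has two divergent terms. The limit dies out for small $\theta$ and survives for large $\theta$ (Theorem \ref{phase}). This also locates the critical point of the lattice model (Theorem \ref{crit}).

The proof has three parts. In Section \ref{blocks} we use self-duality to derive a recursion for the moments in which neither the growth rate nor the square appears. All divergences are thereby confined to one function, the mean density $\tau_t$ of a family grown from an infinitesimal mass. In Section \ref{family} we determine $\tau_t$ up to an error of order $t^{5/4}$, uniformly in the mesh size. In Section \ref{limit} we deduce that two fine lattices have the same transition law over a time step $t$, up to an error of the same order. Duality ensures that the errors of successive steps only add up, and convergence follows.

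For $d=1$, equation \eqref{spde} needs no renormalization. Mueller and Tribe proved its phase transition \cite{MT94} and derived it from the long-range contact process \cite{MT95}. Its self-duality was used by Horridge and Tribe \cite{HT}, and that of the lattice model is due to Hutzenthaler and Wakolbinger \cite{HW}. Recent work on density-dependent branching noise \cite{LXY} also concerns the line. For $d=2,3$, Evans and Perkins \cite{EP94,EP98} and Mytnik \cite{Myt} treated point competition between two \emph{different} species, where no relatives compete and no renormalization occurs. Durrett and Perkins \cite{DP} showed that the long-range contact process in $d\ge2$ rescales to super-Brownian motion, with competition reduced to a constant drift, and they found the leading correction to its critical value. The Gaussian limits of van der Hofstad and Sakai \cite{HS} for $d\le4$ stop just short of the scale on which competition becomes nonlinear. The local limits in \cite{EKLRT} are deterministic. To our knowledge, no interacting solution of \eqref{spde} has been constructed before in any dimension $d\ge2$.

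Several of our tools have antecedents. The tree bounds are analogues of those of Aizenman and Newman \cite{AN}. The combination of finite-order inequalities with a continuity argument in Section \ref{family} follows the approach of Brydges, Fr\"ohlich and Sokal to $\varphi^4_3$ \cite{BFS}; see also Bolthausen's construction of the polymer measure \cite{Bol}. The interpolation in Section \ref{limit} combines Lindeberg's replacement method with the usual proof of uniqueness by duality.

\section{Model and main results}

\subsection{The lattice population}

Let $d\in\{2,3\}$, $c>0$ and $0<\eps\le1$. On $\eps\Z^d$ consider the system
\begin{equation}\label{sde}
dX_t(x)=\big(\Delta_\eps X_t(x)+\theta_\eps X_t(x)-cX_t(x)^2\big)\,dt+\sqrt{2c\,\eps^{-d}X_t(x)}\,dB_t(x).
\end{equation}
Here the $B(x)$ are independent Brownian motions and $\Delta_\eps f(x)=\eps^{-2}\sum_{|y-x|=\eps}(f(y)-f(x))$. We write $X^\eps$ when the mesh size matters. A lattice function is identified with the step function that is constant on the cubes of side $\eps$ centred at the lattice points. We put $\la f,g\ra=\int fg$. An initial state $\nu\in L^1_+(\R^d)$ is replaced by its averages over these cubes, and $\E_\nu$ denotes the corresponding expectation.

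We use the following known facts (see \cite{HW}). The system has a unique nonnegative strong solution. The solution increases with the initial state and with $\theta_\eps$, and it decreases when mass is removed. It is dominated by the super-random walk obtained by deleting the term $-cX^2$. Finally, it is \emph{self-dual}:
\begin{equation}\label{dual}
\Lambda_t(\nu,\psi):=\E_\nu e^{-\la X_t,\psi\ra}=\E_\psi e^{-\la X_t,\nu\ra},\qquad\nu,\psi\in L^1_+ .
\end{equation}
Indeed, the generator maps $e^{-\la\nu,\psi\ra}$ to $\big(c\la\nu^2,\psi\ra+c\la\nu,\psi^2\ra-\la\nu,(\Delta_\eps+\theta_\eps)\psi\ra\big)e^{-\la\nu,\psi\ra}$, which is symmetric in the lattice functions $\nu$ and $\psi$.

\subsection{The continuum limit}

Let $G=(2\pi)^{-3}\int_{[-\pi,\pi]^3}\big(\sum_j2(1-\cos k_j)\big)^{-1}dk$, and define
\begin{equation}\label{counter}
C_\eps=\begin{cases}\dfrac{c^2}{2\pi}\log\dfrac1\eps,&d=2,\\[3mm]
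\dfrac{Gc^2}{\eps}-\dfrac{4\pi-3\sqrt3}{48\pi^3}\,c^4\log\dfrac1\eps,&d=3.\end{cases}
\end{equation}
Let $\mathcal M$ be the space of Radon measures on $\R^d$ with the vague topology, and let $C_c^+$ be the set of nonnegative continuous functions with compact support.

\begin{theorem}\label{main}
Suppose that $\theta_\eps-C_\eps\to\theta\in\R$ as $\eps\to0$, and let $\mu\in C_c^+$. Then $X^\eps$, started from $\mu$, converges in distribution in $C(\R_+,\mathcal M)$. The law of the limit $X$ depends only on $c$, $\theta$ and $\mu$. Each $X_t$ is a.s.\ a finite measure, and the following hold for all $\mu,\varphi\in C_c^+$.
\begin{enumerate}
\item[(i)] $X$ is a time-homogeneous Markov process.
\item[(ii)] $\E_\mu e^{-\la X_t,\varphi\ra}=\E_\varphi e^{-\la X_t,\mu\ra}$.
\item[(iii)] As $t\downarrow0$,
\[
\operatorname{Var}_\mu\la X_t,\varphi\ra=2ct\la\mu,\varphi^2\ra+o(t),\qquad
2\E_\mu\la X_t,\varphi\ra-\E_{2\mu}\la X_t,\varphi\ra=2ct\la\mu^2,\varphi\ra+o(t).
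\]
\end{enumerate}
\end{theorem}

Part (iii) shows that both the noise and the competition term of \eqref{spde} are present in the limit, with their original coefficients. In particular $X$ is not a branching process, since the mean of such a process is linear in $\mu$.

\subsection{Survival and extinction}

We say that a population \emph{dies out} if its total mass tends to $0$ in probability, and that it \emph{survives} otherwise.

\begin{theorem}\label{phase}
For every $c>0$ there is $\theta_*\in\R$ with the following property. If $\theta<\theta_*$, the limit $X$ dies out for every $\mu\in C_c^+$. If $\theta>\theta_*$, it survives for some $\mu\in C_c^+$.
\end{theorem}

For the system \eqref{sde} on $\Z^d$, that is for $\eps=1$, let $\theta_{\rm crit}(c)$ be the infimum of the growth rates for which some finitely supported initial state survives.

\begin{theorem}\label{crit}
As $c\downarrow0$,
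\[
\theta_{\rm crit}(c)=\begin{cases}\dfrac{c^2}{2\pi}\log\dfrac1c+O(c^2),&d=2,\\[3mm]
Gc^2-\dfrac{4\pi-3\sqrt3}{24\pi^3}\,c^4\log\dfrac1c+O(c^4),&d=3.\end{cases}
\]
\end{theorem}

Theorem \ref{main} is proved in Section \ref{limit}, and Theorems \ref{phase} and \ref{crit} in Section \ref{survival}. All estimates are written with the exponents of dimension three. On bounded time intervals they hold in dimension two as well, so both cases are treated together.

\section{Building blocks from duality}\label{blocks}

In this section and the next, space variables are lattice points, $\int dx$ means $\eps^d\sum_x$, and $*$ is the corresponding convolution. We put $\delta_y=\eps^{-d}\mathbf 1_{\{y\}}$.

\subsection{A moment identity}

For $y=(y_1,\dots,y_k)$ let $M^{(k)}_t(\nu;y)=\E_\nu\prod_iX_t(y_i)$, and write $m=M^{(1)}$. Let $N$ be the martingale part of \eqref{sde}. The covariation of $\la N,f\ra$ and $\la N,g\ra$ grows at rate $2c\la X,fg\ra$.

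\begin{lemma}\label{identity}
The limits
\[
\tau^{(k)}_t(y;z_1,\dots,z_k)=\lim_{a\downarrow0}a^{-1}M_t^{(k)}(a\delta_y;z_1,\dots,z_k),\qquad
h_t(\nu;y,z)=\lim_{a\downarrow0}a^{-1}\E_{a\delta_y}\big[X_t(z)e^{-\la\nu,X_t\ra}\big]
\]
exist, and $h_t(\nu;y,\cdot)$ is the gradient of $\nu\mapsto m_t(\nu;y)$. Put
\[
m^{[j]}_t(\nu;y)=\int\tau_t^{(j)}(y;w)\,\nu^{\otimes j}(w)\,dw,\qquad
h^{[j]}_t(\nu;y,z)=\int\tau_t^{(j+1)}(y;z,w)\,\nu^{\otimes j}(w)\,dw .
\]
Then $(h^{[1]})^2\le h^{[0]}h^{[2]}$, and for all $n\ge0$
\begin{equation}\label{alt}
0\le(-1)^n\Big(m+\sum_{j=1}^n\frac{(-1)^j}{j!}m^{[j]}\Big)\le\frac{m^{[n+1]}}{(n+1)!},\qquad
0\le(-1)^n\Big(h-\sum_{j=0}^{n-1}\frac{(-1)^j}{j!}h^{[j]}\Big)\le\frac{h^{[n]}}{n!}.
\end{equation}
Moreover, under $\P_\nu$ and for $s\le t$,
\begin{equation}\label{mart}
m_{t-s}(X_s;y)=m_t(\nu;y)+\int_0^s\la h_{t-r}(X_r;y,\cdot),dN_r\ra,
\end{equation}
and
\begin{equation}\label{rec}
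M^{(k)}_t(\nu;y)=\prod_{i=1}^km_t(\nu;y_i)+2c\sum_{i<j}\int_0^t\E_\nu F^{ij}_{t-s}(X_s;y)\,ds,
\end{equation}
where
\[
F^{ij}_u(\nu;y)=\la\nu,h_u(\nu;y_i,\cdot)\,h_u(\nu;y_j,\cdot)\ra\prod_{l\ne i,j}m_u(\nu;y_l).
\]
\end{lemma}

\begin{proof}
By \eqref{dual},
\[
a^{-1}\big(1-\Lambda_t(\nu,a\delta_y)\big)=a^{-1}\E_{a\delta_y}\big[1-e^{-\la\nu,X_t\ra}\big].
\]
The left side tends to $m_t(\nu;y)$ as $a\downarrow0$. For fixed $\eps$, comparison with super-random walk gives $\E_{a\delta_y}\la X_t,1\ra^k=O(a)$ for every $k$. Hence the $\nu$-derivatives of each order of the right side are bounded, uniformly in $a\le1$ and $\nu$. They are therefore uniformly approximated by difference quotients, and so they converge too. This gives the limits and the statement on the gradient. The inequalities follow from Cauchy--Schwarz and from Taylor's formula for $e^{-x}$, $x\ge0$.

By \eqref{dual}, $\Lambda_t(\nu,a\delta_y)$ is smooth in $\nu$ and continuously differentiable in $t$. It\^o's formula thus represents the martingale $s\mapsto\Lambda_{t-s}(X_s,a\delta_y)$ as the integral of its gradient against $N$. Dividing by $a$ and letting $a\downarrow0$ gives \eqref{mart}. It\^o's formula for the product of $k$ such martingales gives \eqref{rec}.
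\end{proof}

We write $\tau_t(x)=\tau^{(1)}_t(0;x)$. This function is even. By \eqref{alt} and the Markov property,
\begin{equation}\label{sub}
0\le h_t(\nu;y,z)\le\tau_t(z-y),\qquad m_t(\nu)\le\tau_t*\nu,\qquad\tau_{s+t}\le\tau_s*\tau_t .
\end{equation}

\subsection{Tree bounds}

Fix $T\ge1$ and $\lambda\in[0,1/\eps]$. Call $t>0$ \emph{admissible} if $t\le T$ and $\lambda^2t\le T$. Only admissible times are considered. The symbol $\lesssim$ hides constants that are independent of $\eps$, $\lambda$ and $t$, and uniform for $c$ in bounded sets.

Let $\|f\|_r$ be the $L^r$ norm of $e^{\lambda|x|}f(x)$. Young's inequality holds for these norms. The weight is needed only to control spatial tails, and one may take $\lambda=0$ on a first reading. Put $\alpha(r)=\frac32(1-\frac1r)$. For a translation invariant kernel $\Phi(y;z,w)$, where $w$ may be a tuple, let
\[
\|\Phi\|_{r_0,r}=\big\|z\mapsto\|\Phi(0;z,\cdot)\|_{L^r(dw)}\big\|_{r_0}.
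\]
For any kernel $A$, let $\|A\|_{\rm op}$ be the norm of the operator with kernel $|A|$ between unweighted $L^2$ spaces.

Let $\mathsf B^{ij}_u$ be the operator that splits one of $k-1$ variables into the two variables $i,j$, and then convolves each of the $k$ variables with $\tau_u$. For example, $\mathsf B^{12}_uf(z,w)=\int f(a)\tau_u(z-a)\tau_u(w-a)\,da$. By \eqref{rec} and \eqref{sub}, for $k\ge2$,
\begin{equation}\label{tree}
M^{(k)}_t(\nu)\le(\tau_t*\nu)^{\otimes k}+2c\sum_{i<j}\int_0^t\mathsf B^{ij}_{t-s}M_s^{(k-1)}(\nu)\,ds,\qquad
\tau^{(k)}_t\le2c\sum_{i<j}\int_0^t\mathsf B^{ij}_{t-s}\tau_s^{(k-1)}ds .
\end{equation}
For $k=2$ we denote the last expression by $V_t$.

\begin{lemma}\label{trees}
Suppose that
\begin{equation}\label{hyp}
\|\tau_t\|_1+t^{3/4}\|\tau_t\|_2\le K\qquad\text{for all }t\le t_0 .
\end{equation}
Then the following hold for $t\le t_0$, with constants depending on $K$.
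\begin{enumerate}
\item[(a)] $\|\tau_t\|_r\lesssim t^{-\alpha(r)}$ for $1\le r\le\infty$.
\item[(b)] $\|\mathsf B^{ij}_t\|_{\rm op}\lesssim t^{-3/4}$ and $\|\tau_t^{(k+1)}\|_{\rm op}\lesssim t^{k/4}$. Also $M^{(k)}_t(\nu)\le\sum_{j=1}^kA_j\nu^{\otimes j}$ for nonnegative kernels $A_j$ with $\|A_j\|_{\rm op}\lesssim1$.
\item[(c)] $\|\tau^{(k+1)}_t\|_{r_0,r}\lesssim t^{-\alpha(r_0)+k(1-\alpha(r))}$ for $1\le r_0\le\infty$ and $1\le r<3$. For $k=1$ the same bound holds for $V_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{sub}, $\|\tau_t\|_\infty\le\|\tau_{t/2}\|_2^2$, and interpolation gives (a). Minkowski's inequality gives $\|\mathsf B^{12}_tf(z,\cdot)\|_{L^2}\le\|\tau_t\|_2\,(\tau_t*|f|)(z)$. This proves the first bound in (b), and the others follow by iterating \eqref{tree}.

For (c), iteration of \eqref{tree} gives a finite sum of binary trees, integrated over their branching times $0<s_1<\dots<s_k<t$. Each edge carries a convolution of at most $k+1$ functions $\tau$. If the total duration of such a convolution is $v$, its $L^r$ norm is $\lesssim v^{-\alpha(r)}$, by Young's inequality with the $L^r$ norm on the longest factor. Of the two leaves attached to the last branch point, at least one is a $w$-variable. Take the $L^r$ norm in that variable. By Minkowski's inequality this deletes its edge at the cost of a factor $(t-s_k)^{-\alpha(r)}$. After $k$ such deletions a single edge from $0$ to $z$ remains, which contributes $t^{-\alpha(r_0)}$. Since $\alpha(r)<1$, we can integrate over the $s_i$.
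\end{proof}

\section{The mean density of a single family}\label{family}

Let $p_t$ be the kernel of $e^{t\Delta_\eps}$, and let $(f\star g)_t=\int_0^tf_s*g_{t-s}\,ds$. Taking expectations in \eqref{sde} gives
\begin{equation}\label{dyson}
\tau=p+p\star(\theta_\eps\tau-Q),\qquad Q_t(x):=c\,\tau_t^{(2)}(0;x,x).
\end{equation}
Both terms in the bracket diverge as $\eps\to0$. The task of this section is to exhibit their cancellation.

Put $[f]_t=\|f_t\|_1+t^{3/4}\|f_t\|_2$. We write $f\in\cO(a)$ if $[f]_t\lesssim t^a$, and $f\in\cO_1(a)$ if $\|f_t\|_1\lesssim t^a$. The inequalities of Young and Cauchy--Schwarz give the following rules:
\begin{gather*}
\cO(a)\star\cO(b)\subset\cO(a+b+1)\quad(a,b>-1),\qquad
\cO(a)\star\cO_1(b)\subset\cO(a+b+1)\quad(a\ge0,\ b>-1),\\
\cO(a)\cdot\cO(b)\subset\cO_1(a+b-\tfrac32).
\end{gather*}
With $\omega_t(z)=(t+|z|^2)e^{2\lambda|z|}$, the standard estimates for the simple random walk read
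\begin{equation}\label{heat}
\|p_t\|_r\lesssim t^{-\alpha(r)},\qquad\|\nabla_\eps p_t\|_1\lesssim t^{-1/2},\qquad\int\omega_tp_t\lesssim t,\qquad\int\omega_t^2p_t^2\lesssim t^{1/2},
\end{equation}
where $\nabla_\eps$ is the lattice gradient.

\subsection{The divergent part of the growth rate}

For a function $f_t(x)$, even in $x$, define
\[
S[f]_t(x)=16c^4\iint_{v+v'+v''=t}\iint f_v(z)\,(f_v*f_{v'})(b)\,f_{v'}(b-z)\,f_{v''}(x-b)\,f_{v'+v''}(x-z)\,dz\,db\,dv\,dv',
\]
where $v,v',v''\ge0$. This expression is linear in each of its six factors, and
\begin{equation}\label{Sint}
\int S[f]_t\,dx=16c^4\iint\int(f_v*f_v*f_{v'})\;f_{v'}\;(f_{v''}*f_{v'+v''})\,dy\,dv\,dv' .
\end{equation}
Suppose that all six factors are in $\cO(0)$. Apply \eqref{Sint} to $e^{\lambda|x|}|f|$, and bound the two brackets in supremum norm by $v^{-3/4}(v+v')^{-3/4}$ and $(v'')^{-3/4}(v'+v'')^{-3/4}$. The resulting time integral is a finite multiple of $t^{-1}$. By multilinearity,
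\begin{equation}\label{Sdiff}
f,g\in\cO(0),\quad f-g\in\cO(\tfrac12)\qquad\Longrightarrow\qquad S[f]-S[g]\in\cO_1(-\tfrac12).
\end{equation}
Bounding $p_{v+v'}(b)$ and $p_{v'+v''}(x-z)$ by their suprema also gives
\begin{equation}\label{Sp}
S[p]_t\lesssim p_t\iint(v+v')^{-3/2}(v'+v'')^{-3/2}\,dv\,dv'\lesssim t^{-1}p_t .
\end{equation}

For $i=1,2$ we now define, successively,
\begin{gather*}
\Sigma_1=2c^2p^2,\qquad q=J_1\star p,\qquad\Sigma_2=4c^2pq-S[p],\\
\bar\Sigma_i(u)=\int\Sigma_i(u,z)\,dz,\qquad\kappa_i=\int_0^1\bar\Sigma_i(u)\,du,\qquad J_i=\kappa_ip-\Sigma_i\star p .
\end{gather*}

\begin{lemma}\label{J}
We have $J_1\in\cO(-\frac12)$, $q\in\cO(\frac12)$ and $J_2\in\cO(-\frac18)$. For each $t>0$, the step functions $J_1(t)$, $q_t$ and $J_2(t)$ converge in $L^1(\R^d)\cap L^2(\R^d)$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Suppose that $\int|\Sigma_i(u)|\,\omega_u\lesssim u^{1-a}$ for some $a\in(1,2)$. Write
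\begin{equation}\label{split}
J_i(t)=p_t\int_{t/2}^1\bar\Sigma_i(u)\,du-\int_{t/2}^t\Sigma_i(u)*p_{t-u}\,du+\int_0^{t/2}\big(\bar\Sigma_i(u)\,p_t-\Sigma_i(u)*p_{t-u}\big)\,du .
\end{equation}
The first two terms are in $\cO(1-a)$. Since $\Sigma_i$ is even in space, the last integrand equals
\[
\int\Sigma_i(u,z)\Big(p_t-\tfrac12p_{t-u}(\cdot+z)-\tfrac12p_{t-u}(\cdot-z)\Big)dz .
\]
By \eqref{heat} and the semigroup property, the bracket has $\|\cdot\|_r$ norm $\lesssim\omega_u(z)\,t^{-1-\alpha(r)}$. Hence $J_i\in\cO(1-a)$.

For $\Sigma_1$ the assumption holds with $a=\frac32$, by \eqref{heat}. This gives the bounds on $J_1$ and $q$. Cauchy--Schwarz, \eqref{heat} and \eqref{Sp} now give $\int|\Sigma_2(u)|\,\omega_u\lesssim1$, so we may take $a=\frac98$ for $\Sigma_2$.

By the local limit theorem, $p_t$ converges in $L^1\cap L^\infty$ to the heat kernel $p^0_t$ of $\Delta$, for each $t>0$. The bounds above dominate all the time integrals. Thus $J_1$, $q$, $\Sigma_2$ (in $L^1$) and $J_2$ converge in turn.
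\end{proof}

\begin{lemma}\label{kappa}
The difference $\kappa_1+\kappa_2-C_\eps$ has a finite limit as $\eps\to0$.
\end{lemma}

\begin{proof}
We have $\kappa_1=c^2\int_0^2p_u(0)\,du$. If $d=2$, this is $C_\eps+\text{const}+o(1)$ by the local limit theorem. Also $\|p_t\|_{L^2}\lesssim t^{-1/2}$ and $\|p_t\|_{L^\infty}\lesssim t^{-1}$ in this case. Hence $|\bar\Sigma_2(t)|\lesssim t^{-3/4}$, and $\kappa_2$ converges.

Let $d=3$. Then $\kappa_1=Gc^2/\eps-k_\eps$, where $k_\eps=c^2\int_2^\infty p_u(0)\,du$ converges. Put $I(t_1,t_2,t_3)=\int p_{t_1}p_{t_2}p_{t_3}$. Since $q_t=\kappa_1tp_t-\int_0^t(t-u)\,\Sigma_1(u)*p_{t-u}\,du$, we get $\bar\Sigma_2(t)=c^4\sigma_\eps(t)-4c^2k_\eps\,t\,p_{2t}(0)$ with
\[
\sigma_\eps(t)=8\int_0^\infty\big(t\,p_{2t}(0)p_{2u}(0)-(t-u)_+I(u,u,2t-u)\big)du-16\iint I(2v+v',v',v'+2v'')\,dv\,dv' .
\]
The integral over $[0,1]$ of the term containing $k_\eps$ converges.

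Consider $\sigma_\eps(1)$. Uniformly in $\eps$, the first integrand is $\lesssim u^{-1/2}\wedge u^{-3/2}$ in modulus, and the second is $\lesssim(v+v')^{-3/2}(v'+v'')^{-3/2}$. So the regions $u<\eps^{1/10}$ and $v'<\eps^{1/10}$ contribute at most a positive power of $\eps$. Elsewhere we use the local limit theorem in the form $\|p_t-p_t^0\|_{L^\infty}\lesssim\eps t^{-2}$. It follows that $\sigma_\eps(1)=\sigma_0+O(\eps^\eta)$ for some $\eta>0$, where $\sigma_0$ is the same expression with $p^0$ in place of $p$. By scaling, $\sigma_\eps(t)=t^{-1}\sigma_{\eps/\sqrt t}(1)=\eps^{-2}\sigma_1(t/\eps^2)$, and $\sigma_1$ is bounded near $0$. Therefore
\[
\int_0^1\sigma_\eps(t)\,dt=2\sigma_0\log\frac1\eps+\text{const}+o(1).
\]

For $p^0$ we have $I=(4\pi)^{-3}(t_1t_2+t_2t_3+t_3t_1)^{-3/2}$. In the second integral we integrate out $v$ and write $y=v'$. This gives
\[
\sigma_0=\frac8{(8\pi)^3}\int_0^\infty\Big(1-\frac{(1-u)_+}{(1-u/4)^{3/2}}\Big)\frac{du}{u^{3/2}}-\frac{16}{(4\pi)^3}\int_0^1\frac{(1-y)\,dy}{(1+2y)\sqrt{y(4-y)}},
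\]
where the fraction in the first integrand is read as $0$ for $u\ge1$. Substituting $4\sin^2\phi$ for the variable on $[0,1]$, one finds that the two integrals equal $2\sqrt3$ and $\pi/6$. Hence $2\sigma_0=-(4\pi-3\sqrt3)/(48\pi^3)$.
\end{proof}

The combination $4\pi-3\sqrt3$ also appears in the logarithmic term of the energy of the dilute Bose gas \cite{Wu}.

\subsection{Expansion of the competition term}

\begin{lemma}\label{skeleton}
Assume \eqref{hyp}, and let $W=V-\tau^{(2)}\ge0$. For $t\le t_0$,
\begin{equation}\label{W}
\|W_t\|_{1,r}\lesssim t^{3/2-\alpha(r)},\qquad1\le r\le4 .
\end{equation}
Moreover $Q=(2c^2\tau^2-S[\tau])\star\tau+R$ with $\|R_t\|_1\lesssim c^2t^{1/2}$.
\end{lemma}

\begin{proof}
We use \eqref{rec} with $k=2$ and $\nu=a\delta_0$. We bound $F^{12}$ by polynomials, divide by $a$, and let $a\downarrow0$.

\step{Step 1.} The inequality $0\le h^{[0]}-h\le h^{[1]}$ gives $W_t(0;z,w)\le2c\,(U_t(z,w)+U_t(w,z))$, where
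\[
U_t(z,w)=\int_0^t\iint\tau^{(2)}_{t-v}(0;x,b)\,\tau_v(z-x)\,\tau_v^{(2)}(w;x,b)\,dx\,db\,dv .
\]
Let $f_s(x)=\|\tau^{(2)}_s(0;x,\cdot)\|_{L^{5/2}}$ and $g_v(x)=\|\tau_v^{(2)}(0;x,\cdot)\|_{L^{5/3}}$. By H\"older's inequality,
\[
U_t(z,w)\le\int_0^t\int f_{t-v}(x)\,\tau_v(z-x)\,g_v(x-w)\,dx\,dv .
\]
Lemma \ref{trees}(c) gives $\|f_s\|_1\lesssim s^{1/10}$ and $\|g_v\|_r\lesssim v^{2/5-\alpha(r)}$. By Minkowski's inequality, $\|W_t\|_{1,r}\lesssim\int_0^t(t-v)^{1/10}v^{2/5-\alpha(r)}dv$. Since $\alpha(4)=\frac98<\frac75$, this proves \eqref{W}.

\step{Step 2.} For translation invariant kernels $\Phi,\Psi$, and with $u=t-s$, put
\[
\mathcal B(\Phi,\Psi)_t(x)=\int_0^t\iint\Phi_s(0;z,w)\,\Psi_u(x;z,w)\,\tau_u(x-z)\,dz\,dw\,ds .
\]
Bound $\tau_u$ by its supremum and apply H\"older's inequality in $w$. If $r^*$ is conjugate to $r$, we obtain
\begin{equation}\label{B}
\|\mathcal B(\Phi,\Psi)_t\|_1\lesssim\int_0^tu^{-3/2}\,\|\Phi_s\|_{1,r}\,\|\Psi_u\|_{1,r^*}\,ds .
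\end{equation}
Write $h^2=(h^{[0]})^2-2h^{[0]}(h^{[0]}-h)+(h^{[0]}-h)^2$. Lemma \ref{identity} then yields
\[
0\le h^2-(h^{[0]})^2+2h^{[0]}h^{[1]}\le2h^{[0]}h^{[2]},
\]
and therefore
\[
0\le Q-2c^2\tau^2\star\tau+4c^2\mathcal B(\tau^{(2)},\tau^{(2)})\le4c^2\mathcal B(\tau^{(3)},\tau^{(3)}).
\]
Inserting the definition of $V$ shows that $4c^2\mathcal B(V,V)=S[\tau]\star\tau$. Consequently
\[
0\le R\le4c^2\big(\mathcal B(\tau^{(3)},\tau^{(3)})+\mathcal B(W,V)+\mathcal B(V,W)\big).
\]
Apply \eqref{B} to these three terms with $r=\frac52$, $r=4$ and $r=2$, respectively. By Lemma \ref{trees}(c) and \eqref{W}, the integrands are bounded by multiples of
\[
s^{1/5}u^{-7/10},\qquad s^{3/8}u^{-7/8},\qquad s^{1/4}u^{-3/4}.
\]
Each of them integrates to a multiple of $t^{1/2}$.
\end{proof}

\subsection{Uniform bounds}

From now on we write $\theta_\eps=\vartheta+\kappa_1+\kappa_2$, and we allow constants to depend on an upper bound for $|\vartheta|$. Put
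\[
\Pi=p+q+J_1\star q+(J_2+\vartheta p)\star p .
\]

\begin{proposition}\label{twopoint}
For all admissible times:
\begin{enumerate}
\item[(a)] $\tau\in\cO(0)$ and $\tau-p\in\cO(\frac12)$;
\item[(b)] $\tau-\Pi\in\cO(\frac54)$;
\item[(c)] $\|\tau_t-e^{\vartheta t}p_t\|_1\lesssim c^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho=\tau-p-q$. Suppose that $[\rho]_t\le t^{3/4}$ for all $t\le t_0$. On this interval (a) holds, and so does \eqref{hyp}, with constants independent of $t_0$. Define
\[
\Sigma_3=2c^2\tau^2-S[\tau]-\Sigma_1-\Sigma_2=2c^2\big((\tau-p)^2+2p\rho\big)-\big(S[\tau]-S[p]\big).
\]
By the product rule and \eqref{Sdiff}, $\Sigma_3\in\cO_1(-\frac34)$. Inserting Lemma \ref{skeleton} into \eqref{dyson} gives
\begin{equation}\label{ren}
\tau=p+(J_1+J_2+\vartheta p)\star\tau-p\star\tau\star\Sigma_3-p\star R .
\end{equation}
Subtracting $\Pi$, we get
\[
\tau-\Pi=J_1\star\rho+(J_2+\vartheta p)\star(\tau-p)-p\star\tau\star\Sigma_3-p\star R .
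\]
The four terms are in $\cO(\frac54)$, $\cO(\frac{11}8)$, $\cO(\frac54)$ and $\cO(\frac32)$. Since $\Pi-p-q\in\cO(\frac78)$, we conclude that $[\rho]_t\le Ct^{7/8}$ for $t\le t_0$, where $C$ does not depend on $\eps$, $\lambda$ or $t_0$.

Choose $T_0$ with $CT_0^{1/8}\le\frac12$. For fixed $\eps$, the function $t\mapsto[\rho]_t$ is continuous and is $O(t)$ at zero. So the assumption holds for small $t_0$, and it cannot fail for a first time before $T_0$. For larger admissible times, \eqref{sub} gives $\tau\in\cO(0)$. Thus $\rho\in\cO(\frac34)$ at all admissible times, with a larger constant, and the computation above proves (a) and (b).

The bounds on $J_1$, $J_2$, $\Sigma_3$ and $R$ each carry a factor $c^2$. Since $e^{\vartheta t}p_t$ solves $f=p+\vartheta p\star f$, part (c) follows from \eqref{ren} and Gronwall's inequality.
\end{proof}

In particular, Lemmas \ref{trees} and \ref{skeleton} hold at all admissible times.

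\section{From short times to the continuum limit: proof of Theorem \ref{main}}\label{limit}

Assume that $\theta_\eps-C_\eps\to\theta$. By Lemma \ref{kappa}, $\vartheta$ converges as $\eps\to0$. We compare two mesh sizes $\eps$ and $\eps'$, and mark the objects belonging to $\eps'$ with a prime. All kernels are now regarded as step functions of variables in $\R^d$. Then \eqref{alt}--\eqref{rec} hold for every $\nu\in L^1_+$. We write $\tau_t\nu$ for $m_t^{[1]}(\nu)$, and take $\lambda=0$ unless stated otherwise.

Put $\beta(t)=\|\tau^{(1)}_t-\tau'^{(1)}_t\|_{\rm op}$, which is bounded. By Lemma \ref{J}, $\Pi_t$ converges in $L^1(\R^d)$. Proposition \ref{twopoint}(b) and Schur's test therefore give $\limsup_{\eps,\eps'\to0}\beta(t)\lesssim t^{5/4}$. Define $w_0=1$ and
\[
w_{n+1}(t)=t^{5/4}+\beta(t)+\int_0^tu^{-3/4}\big(w_n(u)+w_n(t-u)\big)\,du .
\]
These functions are bounded, and five applications of Fatou's lemma give
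\begin{equation}\label{w5}
\limsup_{\eps,\eps'\to0}w_5(t)\lesssim t^{5/4}.
\end{equation}

\subsection{Comparison of moments}

For a function $D(\nu;y)$ of $\nu\in L^1_+$ and $y\in(\R^d)^k$, write $D\preceq w$ if
\[
|D(\nu;\cdot)|\le\sum_{j=1}^LA_j\nu^{\otimes j}\quad\text{for all }\nu,\qquad\text{with kernels } A_j\ge0,\quad\|A_j\|_{\rm op}\lesssim w .
\]
Here $L$ must not depend on $\eps$, $\eps'$ or the time parameters. Such bounds multiply under tensor products and can be integrated in time. Lemma \ref{trees}(b) says that $M_t^{(k)}\preceq1$. Hence $D\preceq w$ implies $\E_\nu D(X_s)\preceq w$, for either mesh size.

\begin{lemma}\label{moments}
For all $k\ge1$ and $n\ge0$ we have $M^{(k)}_t-M'^{(k)}_t\preceq w_n(t)$.
\end{lemma}

\begin{proof}
The case $n=0$ is Lemma \ref{trees}(b). Assume the claim for some $n$ and all $k$.

\step{Step 1.} Apply the claim to $a\nu$, with $\nu$ supported in the intersection of two lattice cubes, and let $a\downarrow0$. Summing over these intersections gives
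\begin{equation}\label{lin}
\|\tau_t^{(k)}-\tau'^{(k)}_t\|_{\rm op}\lesssim w_n(t).
\end{equation}
Now use \eqref{alt} with five terms. The remainders involve $\tau^{(6)}_t$, whose norm is $\lesssim t^{5/4}$. We obtain
\begin{equation}\label{mh}
m_t-m_t'\preceq w_n(t)+t^{5/4},\qquad|h_t-h'_t|(\nu;y,z)\le\sum_{j=0}^5\int A_j(y;z,x)\,\nu^{\otimes j}(x)\,dx,
\end{equation}
where $\|A_j\|_{\rm op}\lesssim w_n(t)+t^{5/4}$.

\step{Step 2.} Let $A(y;z,x)$ be a nonnegative kernel. We claim that, as an operator from functions of $(z,x,\tilde x)$ to functions of $(y_1,y_2)$,
\begin{equation}\label{vertex}
\big\|A(y_1;z,x)\,\tau_u^{(j+1)}(y_2;z,\tilde x)\big\|_{\rm op}\lesssim\|A\|_{\rm op}\,u^{-3/4+j/4}.
\end{equation}
Indeed, for fixed $z$ the second factor has $L^2(dy_2\,d\tilde x)$ norm $\|\tau^{(j+1)}_u\|_{2,2}$, by translation invariance. Now take the $L^2$ norm in $y_2$, and use Minkowski's inequality and Lemma \ref{trees}(c).

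\step{Step 3.} Put $u=t-s$. Replace the factors of $F_u^{ij}$ one at a time by their primed versions. By \eqref{sub}, \eqref{mh} and \eqref{vertex},
\[
F_u^{ij}-F_u'^{ij}\preceq u^{-3/4}\big(w_n(u)+u^{5/4}\big).
\]
Next, expand every factor of $F'^{ij}_u$ by \eqref{alt} with five terms. By \eqref{vertex}, $F'^{ij}_u$ is a polynomial in $\nu$ whose kernels have norm $\lesssim u^{-3/4}$, plus a remainder that is $\preceq u^{-3/4+5/4}$. Applying the induction hypothesis to the polynomial, we find
\[
\E_\nu F_u'^{ij}(X_s)-\E_\nu F'^{ij}_u(X'_s)\preceq u^{-3/4}\big(w_n(s)+u^{5/4}\big).
\]
Hence the integral terms of \eqref{rec} for the two mesh sizes differ by $\preceq w_{n+1}(t)$.

\step{Step 4.} For $k\ge2$, the product term in \eqref{rec} does not contribute to the limit $a\downarrow0$ in Step 1. Thus \eqref{lin} holds with $w_{n+1}$ in place of $w_n$. For $k=1$ the same is true, because $\beta\le w_{n+1}$. As in Step 1, it follows that $m_t-m'_t\preceq w_{n+1}(t)$. So the product terms of \eqref{rec} also differ by $\preceq w_{n+1}(t)$.
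\end{proof}

\subsection{Comparison over one time step}

Call a random element $\nu$ of $L^1_+$ \emph{tame} if $\|\E\nu^{\otimes j}\|_{L^2}\lesssim1$ for every $j$. By Lemma \ref{trees}(b), the state at any time $s\le T$ of a population with a tame initial state is tame. If $\nu,\psi$ are independent and tame and $D\preceq w$, then for every integer $l\ge1$
\begin{equation}\label{tame}
\E\big|\la D(\nu),\psi^{\otimes k}\ra\big|^l\le\big\la\E|D(\nu)|^{\otimes l},\E\psi^{\otimes kl}\big\ra\lesssim w^l .
\end{equation}

\begin{lemma}\label{onestep}
Let $\nu,\psi$ be independent and tame. Let $X$ start from $\nu$ and be independent of $\psi$. Then
\begin{equation}\label{fluct}
\E\big|\la X_t,\psi\ra-\la\tau_t\nu,\psi\ra\big|^{10}\lesssim t^{5/4},\qquad\E\big|\Lambda_t(\nu,\psi)-\Lambda_t'(\nu,\psi)\big|\lesssim w_5(t).
\end{equation}
\end{lemma}

\begin{proof}
Put $Z=\la X_t,\psi\ra$, $Z'=\la X'_t,\psi\ra$ and $Z_0=\la\tau_t\nu,\psi\ra$. By \eqref{mart} and \eqref{sub}, $Z-\la m_t(\nu),\psi\ra$ is the terminal value of a martingale whose quadratic variation is at most $2c\int_0^t\la\mathsf B^{12}_{t-s}X_s,\psi^{\otimes2}\ra\,ds$. By \eqref{tame} and Lemma \ref{trees}(b), this integral has $L^5(\P)$ norm $\lesssim t^{1/4}$. Also $m_t(\nu)-\tau_t\nu\preceq t^{1/4}$, by \eqref{alt}. The Burkholder--Davis--Gundy inequality now gives the first bound. In the same way, $\E|Z'-Z_0|^{10}\lesssim t^{5/4}+\beta(t)^{10}\lesssim w_5(t)$.

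Expand $e^{-Z}$ and $e^{-Z'}$ around $Z_0$ to ninth order. The remainders are at most $|Z-Z_0|^{10}$ and $|Z'-Z_0|^{10}$. Since $e^{-Z_0}Z_0^i$ is bounded for each $i$, the conditional expectations of the two Taylor polynomials, given $(\nu,\psi)$, differ by at most a constant times
\[
\sum_{k=1}^9\big|\la M_t^{(k)}(\nu)-M_t'^{(k)}(\nu),\psi^{\otimes k}\ra\big| .
\]
Lemma \ref{moments} and \eqref{tame} complete the proof.
\end{proof}

\subsection{Completion of the proof}

\step{Step 1, Finite-dimensional distributions.} Fix $0<t_1<\dots<t_n\le T$ and $\varphi_1,\dots,\varphi_n\in C_c^+$. Choose a partition $0=s_0<\dots<s_L=t_n$ that contains all the $t_i$ and has mesh at most $\eta$. Let $X$ be the $\eps$-process started from $\mu$; at time $s_0$ we read $X_{s_0}$ as $\mu$ itself.

Independently of $X$, define $\psi_L=\varphi_n,\psi_{L-1},\dots,\psi_0$ as follows. To obtain $\psi_l$, run the $\eps'$-process from $\psi_{l+1}$ for the time $\Delta_l=s_{l+1}-s_l$, and then add $\varphi_i$ if $s_l=t_i$. The $X_{s_l}$ and the $\psi_l$ are tame. The bounds do not depend on the partition, since functions are added at most $n$ times. Put
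\[
H_l=\exp\Big(-\sum_{i:\,t_i<s_l}\la X_{t_i},\varphi_i\ra\Big),\qquad a_l=\E\big[H_l\,e^{-\la X_{s_l},\psi_l\ra}\big].
\]
The Markov property and \eqref{dual} give
\[
a_{l+1}=\E\big[H_{l+1}\Lambda_{\Delta_l}(X_{s_l},\psi_{l+1})\big],\qquad a_l=\E\big[H_{l+1}\Lambda'_{\Delta_l}(X_{s_l},\psi_{l+1})\big].
\]
The number $a_L$ is the Laplace functional $\E\exp(-\sum_i\la X^\eps_{t_i},\varphi_i\ra)$. The number $a_0$ does not depend on $\eps$, so the choice $\eps=\eps'$ shows that it is the same functional for $X^{\eps'}$. By Lemma \ref{onestep} and \eqref{w5},
\[
\limsup_{\eps,\eps'\to0}|a_L-a_0|\lesssim\sum_l\Delta_l^{5/4}\le T\eta^{1/4}.
\]
Since $\eta$ is arbitrary, the Laplace functionals converge. The argument also applies to two different families of growth rates with the same $\theta$. Hence the limit depends only on $c$, $\theta$ and $\mu$.

\step{Step 2, Tightness.} Let $\varphi\in C_c^+$ be smooth, with lattice average $\bar\varphi$. Proposition \ref{twopoint}(a) gives $\|\tau_t\varphi-\bar\varphi\|_{L^2}\lesssim t^{1/2}$. Together with \eqref{fluct} and tameness, this yields
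\[
\E|\la X^\eps_{s+t}-X^\eps_s,\varphi\ra|^{10}\lesssim t^{5/4}.
\]
By Kolmogorov's criterion each $\la X^\eps,\varphi\ra$ is tight, and so $X^\eps$ is tight in $C(\R_+,\mathcal M)$. With Step 1 this proves convergence. Proposition \ref{twopoint}(a) with $\lambda=1$ gives $\E\int e^{|x|}X^\eps_t(x)\,dx\lesssim1$. Hence $X_t$ is a finite measure, and the finite-dimensional distributions also converge for the weak topology. Part (ii) follows from \eqref{dual}.

\step{Step 3, The Markov property.} Let $H$ be a continuous function of finitely many $X_r$, $r\le s$, with $|H|\le1$. Let $Y$ be an independent population started from $\varphi\in C_c^+$. On the lattice, for $0<\eta<t$, duality gives
\[
\E\big[He^{-\la X_{s+t},\varphi\ra}\big]=\E\big[H\Lambda_\eta(X_s,Y_{t-\eta})\big].
\]
By \eqref{fluct} and Proposition \ref{twopoint}(a), replacing $\Lambda_\eta(X_s,Y_{t-\eta})$ by $\exp(-\la X_s,p^0_\eta*Y_{t-\eta}\ra)$ causes an error $O(\eta^{1/8})+o(1)$ as $\eps\to0$. Passing to the limit, we see that the conditional expectation of $e^{-\la X_{s+t},\varphi\ra}$, given the past at time $s$, is within $O(\eta^{1/8})$ of $g_\eta(X_s)$ in $L^1(\P)$. Here $g_\eta(\nu)=\E_\varphi\exp(-\la\nu,p^0_\eta*X_{t-\eta}\ra)$. The conditional expectation therefore equals $\lim_ng_{2^{-n}}(X_s)$ a.s. This function of $X_s$ depends on neither $s$ nor $\mu$, which proves (i).

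\step{Step 4, Competition and noise.} By \eqref{alt}, Lemma \ref{trees}(c) and \eqref{W}, used with $r_0=r=1$,
\[
\la2m_t(\mu)-m_t(2\mu),\varphi\ra=\la m_t^{[2]}(\mu),\varphi\ra+O(t^2)=2c\int_0^t\la\tau_s\varphi,(\tau_{t-s}\mu)^2\ra\,ds+O(t^{3/2}).
\]
By \eqref{mart}, the variance of $\la X_t,\varphi\ra$ equals $2c\int_0^t\E\big\la X_s,\big(\int h_{t-s}(X_s;y,\cdot)\varphi(y)\,dy\big)^2\big\ra ds$. In the integrand, replace $h$ by $h^{[0]}$, and then $\E X_s$ by $\tau_s\mu$. By \eqref{alt} and Lemma \ref{trees}(b), each replacement costs $O(t^{1/4})$. So the variance is
\[
2c\int_0^t\la\tau_s\mu,(\tau_{t-s}\varphi)^2\ra\,ds+O(t^{5/4}).
\]
In both formulas we may replace $\tau$ by $p$, at a cost $O(t^{3/2})$. All errors are uniform in $\eps$, and the moments converge by tameness. Letting first $\eps\to0$ and then $t\to0$ proves (iii). \hfill$\Box$

\section{The phase transition: proof of Theorems \ref{phase} and \ref{crit}}\label{survival}

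We first treat one small value of $c$, and then rescale.

\begin{proposition}\label{block}
There are $c_0,T_1>0$ and $\mu\in C_c^+$ such that the following hold for $c=c_0$ and all small $\eps$.
\begin{enumerate}
\item[(a)] If $\vartheta=-1$, then $\E_\nu\la X_t,1\ra\lesssim e^{-t/2}\la\nu,1\ra$ for all $\nu$ and all $t\ge0$.
\item[(b)] If $\vartheta=1$, then $\P_\mu\big(\la X_{nT_1},1\ra\ge1\text{ for all }n\big)\ge\frac12$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\vartheta=-1$ and $c$ is small, Proposition \ref{twopoint}(c) gives $\int\tau_1\le e^{-1/2}$. Now (a) follows from \eqref{sub}.

Let $\vartheta=1$ and $c\le1$. Let $Q_j$ be the set of lattice points in $je_1+[0,1)^d$. By Proposition \ref{twopoint}(c) we can fix $T$ such that $\int_{Q_{j\pm1}}\tau_T(y-x)\,dy\ge4$ for all $x\in Q_j$, provided that $c$ and $\eps$ are small. Put
\[
\mathcal E(\nu)=\int_0^T\|\tau_s*\nu\|_{L^2}^2\,ds .
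\]
Given a large constant $K$, call $\nu\ge0$ a \emph{$j$-seed} if it is supported in $Q_j$, has mass $1$, and satisfies $\mathcal E(\nu)\le K$. Below, implicit constants depend on neither $K$ nor the integer $L\ge d$ introduced in Step 2. Start $X$ from a $j$-seed $\nu$, and let $\varphi$ be the indicator of $Q_{j+1}$ or of $Q_{j-1}$.

\step{Step 1, Moments.} By \eqref{alt} and \eqref{tree}, $\E\la X_T,\varphi\ra\ge4-O(cK)$. This is at least $3$ if $cK$ is small. By \eqref{mart} and \eqref{sub}, $\operatorname{Var}\la X_T,\varphi\ra\lesssim c$. By \eqref{tree},
\[
\E\,\mathcal E(X_T)\lesssim1+\int_0^T\!\!\int_0^T\|\tau_s*\tau_v\|_{L^2}^2\,dv\,ds\lesssim1+\int_0^T\!\!\int_0^T(s+v)^{-3/2}\,dv\,ds\lesssim1 .
\]

\step{Step 2, Localization.} Let $n_*$ be the largest integer with $2^{n_*/2}\le1/\eps$. Let $D_n$ be the ball about $je_1$ of radius $d+L\sum_{i=1}^n2^{-i/4}$, and let $D$ be the concentric ball of radius $d+8L$. Define $\hat X\le X$ by two kinds of removal. Mass that migrates out of $D$ is removed at once. For $1\le n\le n_*$, the mass outside $D_n$ is removed at each odd multiple of $T2^{-n}$ in $(0,T)$. The process $\hat X$ uses only the Brownian motions in $D$.

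By Proposition \ref{twopoint}(a) with $\lambda=2^{n/2}$,
\[
\int_{|x|>r}\tau_t(x)\,dx\lesssim e^{-2^{n/2}r}\qquad\text{for }t\le T2^{-n},\ n\le n_* .
\]
At time $T2^{-n}$ before a removal of level $n$, all mass lies in $D_{n-1}$. By comparison and \eqref{sub}, the expected mass lost in this removal is $\lesssim\exp(-L2^{n/4})$. Similarly, at any time the expected mass at sites adjacent to $D^c$ is $\lesssim e^{-L/(2\eps)}$. The expected total removed mass is therefore
\[
\lesssim\sum_{n\ge1}2^ne^{-L2^{n/4}}+\eps^{-2}e^{-L/(2\eps)}\lesssim e^{-L/4}.
\]
The computation that gave \eqref{mart} shows that $\la m_{T-s}(\hat X_s),\varphi\ra$ is a martingale apart from the effect of the removals. The gradient of $\la m_{T-s}(\cdot),\varphi\ra$ lies between $0$ and $\tau_{T-s}*\varphi\lesssim1$. Hence $\E\la X_T-\hat X_T,\varphi\ra\lesssim e^{-L/4}$.

\step{Step 3, Comparison with oriented percolation.} By Steps 1 and 2, outside an event of probability $\lesssim c+e^{-L/4}+K^{-1}$ we have $\la\hat X_T,\varphi\ra\ge1$ and $\mathcal E(\hat X_T)\le K$. In that case $\hat X_T$ dominates a seed in the chosen neighbouring cube. Repeat this $L$ times in each direction. Then a $jL$-seed produces both a $(j-1)L$-seed and a $(j+1)L$-seed after time $T_1=LT$, except with probability $\lesssim L(c+e^{-L/4}+K^{-1})$. This attempt uses only Brownian motions within distance $10L$ of $jLe_1$. Its failure probability can be made arbitrarily small by choosing first $L$, then $K$, and then $c=c_0$.

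Call $(j,n)$ closed if $X_{nT_1}$ dominates a $jL$-seed and the attempt from a measurably chosen such seed fails. Given the past at time $nT_1$, attempts at sites more than $20$ apart are independent. We now use \cite[Theorem 4.1]{Dur}: for each $M$ there is $\eta>0$ such that, if any $k$ sites at mutual distance greater than $M$ are all closed with probability at most $\eta^k$, then with probability at least $\frac12$ an infinite oriented open path starts at the origin. Finally, any $\mu\in C_c^+$ with $\mu\ge2$ on $[-1,2]^d$ dominates a $0$-seed when $K$ is large and $\eps$ is small. This proves (b).
\end{proof}

If $X$ solves \eqref{sde} with parameters $(\eps,c,\theta_\eps)$, then $\ell^{-d/2}X_{t/\ell^2}(x/\ell)$ solves it with parameters
\begin{equation}\label{scale}
\big(\ell\eps,\ \ell^{(d-4)/2}c,\ \ell^{-2}\theta_\eps\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{phase}]
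Both parts of Proposition \ref{block} pass to the limit, because the finite-dimensional distributions of the total mass converge. Monotonicity in the growth rate passes to the limit as well. With Lemma \ref{kappa}, this proves the theorem for $c=c_0$. By \eqref{counter}, the difference $\ell^{-2}C_\eps(c)-C_{\ell\eps}(\ell^{(d-4)/2}c)$ does not depend on $\eps$. Hence \eqref{scale} reduces every $c$ to $c_0$, with an increasing affine change of $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
By Proposition \ref{block} and Lemma \ref{kappa}, the critical growth rate for mesh size $\eps$ and coefficient $c_0$ is $C_\eps(c_0)+O(1)$. Apply \eqref{scale} with $\ell=1/\eps$. This gives $\theta_{\rm crit}(c)=\eps^2(C_\eps(c_0)+O(1))$, where $c^2=c_0^2\eps^{4-d}$. Inserting \eqref{counter} proves the claim.
\end{proof}

\section{Outlook: several types and genealogies}

We have constructed the population process, but not its genealogy. One would like to equip $X$ with an evolving genealogy and with several types under selection, as is done in \cite{BGKTW} for bounded competition. A labelled population no longer satisfies \eqref{dual}, so the stability used in Section \ref{limit} would need another source. We also leave open whether the long-range contact process and the model of \cite{BP} converge to $X$ in their critical windows, and whether the error terms in Theorem \ref{crit} have limits determined by $\theta_*$.

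{\footnotesize
\begin{thebibliography}{99}
\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36 (1984).
\bibitem{BGKTW} A. Blancas, S. Gufler, S. Kliem, V. C. Tran and A. Wakolbinger. Evolving genealogies for branching populations under selection and competition. \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem{BP} B. Bolker and S. W. Pacala. Using moment equations to understand stochastically driven spatial pattern formation in ecological systems. \emph{Theor. Popul. Biol.} 52 (1997).
\bibitem{Bol} E. Bolthausen. On the construction of the three dimensional polymer measure. \emph{Probab. Theory Related Fields} 97 (1993).
\bibitem{BFS} D. C. Brydges, J. Fr\"ohlich and A. D. Sokal. A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories. \emph{Comm. Math. Phys.} 91 (1983).
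\bibitem{CS} J. L. Cardy and R. L. Sugar. Directed percolation and Reggeon field theory. \emph{J. Phys. A} 13 (1980).
\bibitem{Dur} R. Durrett. Ten lectures on particle systems. In \emph{Lecture Notes in Math.} 1608, Springer, 1995.
\bibitem{DP} R. Durrett and E. A. Perkins. Rescaled contact processes converge to super-Brownian motion in two or more dimensions. \emph{Probab. Theory Related Fields} 114 (1999).
\bibitem{Eth} A. M. Etheridge. Survival and extinction in a locally regulated population. \emph{Ann. Appl. Probab.} 14 (2004).
\bibitem{EKLRT} A. M. Etheridge, T. G. Kurtz, I. Letter, P. L. Ralph and T. Tsui Ho Lung. Looking forwards and backwards: dynamics and genealogies of locally regulated populations. arXiv:2305.14488.
\bibitem{EP94} S. N. Evans and E. A. Perkins. Measure-valued branching diffusions with singular interactions. \emph{Canad. J. Math.} 46 (1994).
\bibitem{EP98} S. N. Evans and E. A. Perkins. Collision local times, historical stochastic calculus, and competing superprocesses. \emph{Electron. J. Probab.} 3 (1998).
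\bibitem{FM} N. Fournier and S. M\'el\'eard. A microscopic probabilistic description of a locally regulated population and macroscopic approximations. \emph{Ann. Appl. Probab.} 14 (2004).
\bibitem{HS} R. van der Hofstad and A. Sakai. Gaussian scaling for the critical spread-out contact process above the upper critical dimension. \emph{Electron. J. Probab.} 9 (2004).
\bibitem{HT} P. Horridge and R. Tribe. On stationary distributions for the KPP equation with branching noise. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 40 (2004).
\bibitem{HW} M. Hutzenthaler and A. Wakolbinger. Ergodic behavior of locally regulated branching populations. \emph{Ann. Appl. Probab.} 17 (2007).
\bibitem{Jan} H. K. Janssen. On the nonequilibrium phase transition in reaction-diffusion systems with an absorbing stationary state. \emph{Z. Phys. B} 42 (1981).
\bibitem{LXY} P.-S. Li, J. Xiong and X. Yang. Well-posedness and particle approximation for a stochastic heat equation with density-dependent branching noise. arXiv:2612.06210.
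\bibitem{MT94} C. Mueller and R. Tribe. A phase transition for a stochastic PDE related to the contact process. \emph{Probab. Theory Related Fields} 100 (1994).
\bibitem{MT95} C. Mueller and R. Tribe. Stochastic p.d.e.'s arising from the long range contact and long range voter processes. \emph{Probab. Theory Related Fields} 102 (1995).
\bibitem{Myt} L. Mytnik. Uniqueness for a competing species model. \emph{Canad. J. Math.} 51 (1999).
\bibitem{Wu} T. T. Wu. Ground state of a Bose system of hard spheres. \emph{Phys. Rev.} 115 (1959).
\end{thebibliography}
}

\end{document}
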